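\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bB}{\mathbb{B}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cone}{\mathrm{cone}}
\newcommand{\Cov}{\mathrm{Cov}}
\allowdisplaybreaks

\begin{document}
\title{A Friedman--Ornstein theorem for free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every tail trivial Markov random field with summable correlations over a finitely generated non-abelian free group is measurably conjugate to a Bernoulli shift. Such fields are therefore classified by the $f$-invariant. We do not assume weak interaction, positivity, symmetry or uniqueness of the Gibbs measure. For example, the three-spin model is Bernoulli throughout its non-reconstruction phase. The proof rests on a cancellation theorem for Bernoulli factors, obtained by rewiring the Cayley tree inside a measured groupoid.
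\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The classical isomorphism theory has two parts. Entropy classifies the Bernoulli shifts \cite{Or70}, and many natural systems turn out to be Bernoulli. The second part begins with the theorem of Friedman and Ornstein \cite{FO70} that every mixing finite-state Markov chain over $\Z$ is measurably conjugate to a Bernoulli shift.

The first part is now available far beyond amenable groups. Bowen introduced the $f$-invariant for actions of free groups \cite{Bo10a}, sofic entropy for actions of sofic groups \cite{Bo10b}, and a relative entropy for class-bijective extensions of sofic groupoids \cite{Bo14}. Each of these recovers the base entropy of a Bernoulli shift. Conversely, Bernoulli shifts of equal base entropy are isomorphic \cite{St75,Se22}.

Much less is known about the second part, even for free groups. In \cite[\S8.3]{Bo10c}, Bowen found mixing Markov chains over a free group with negative $f$-invariant. These are not Bernoulli, and he raised the problem of classifying mixing Markov chains up to conjugacy. He later showed that all properly ergodic chains are orbit equivalent \cite{Bo17} and that mixing chains factor onto Bernoulli shifts \cite[Theorem 7.7]{Bo20}. Lind and Schmidt \cite{LS22} exhibited an algebraic action of a free group that is Bernoulli for a non-obvious reason. There is also a large literature on whether a given Markov chain is a \emph{factor} of a Bernoulli shift; see \cite{Ly17}, and \cite{OAI26} for the sharp result on the Ising model. That literature does not decide the isomorphism problem, since Ornstein's theorem that factors of Bernoulli shifts are Bernoulli can fail for non-amenable groups \cite{Po06,Au16}.

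The purpose of this paper is to prove a Friedman--Ornstein theorem for free groups. Let $G$ be a free group of finite rank $r\ge 2$, let $A$ be a finite set and let $\mu$ be a shift-invariant probability measure on $A^G$. We say that $\mu$
\begin{itemize}
\item is a \emph{Markov random field} if there is $k$ such that, for every finite $\Lambda\subset G$, the conditional law of $x_\Lambda$ given $x_{G\setminus\Lambda}$ depends only on the coordinates within distance $k$ of $\Lambda$;
\item is \emph{tail trivial} if $\bigcap_\Lambda\sigma(x_{G\setminus\Lambda})$ is trivial modulo $\mu$, where $\Lambda$ runs over finite sets;
\item has \emph{summable correlations} if $\sum_{g\in G}|\Cov_\mu(\phi,\psi\circ g)|<\infty$ whenever $\phi$ and $\psi$ depend on finitely many coordinates.
\end{itemize}
For a finite-state Markov chain over $\Z$, each of the last two conditions is equivalent to mixing. On a tree, tail triviality is also known as non-reconstruction.

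\begin{thm}\label{thm:main}
If $\mu$ is a tail trivial Markov random field with summable correlations, then $G\curvearrowright(A^G,\mu)$ is measurably conjugate to a Bernoulli shift.
\end{thm}

Together with \cite{Bo10a,Bo10b,St75}, this gives the following classification.

\begin{cor}
Two fields as in Theorem \ref{thm:main} are measurably conjugate if and only if they have the same $f$-invariant. The $f$-invariant of such a field equals its Rokhlin entropy and its sofic entropy with respect to every sofic approximation.
\end{cor}

For a Markov chain the invariant is explicit \cite{Bo10c}: if $s_1,\dots,s_r$ are the free generators then
$$f(\mu)=(1-r)H(x_e)+\sum_{i=1}^r H(x_e\,|\,x_{s_i}).$$

Theorem \ref{thm:main} allows hard constraints, strong interactions and multiple Gibbs measures. For instance, it applies to the three-spin model, a standard model of a glass, at every temperature at which reconstruction is impossible (Example \ref{ex:3spin}). It is not a classification of all mixing chains. In particular, it says nothing about the free Ising model between its uniqueness and reconstruction thresholds, where correlations are not summable.

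Let us describe the difficulty. One might try to reveal the coordinates of $x$ little by little and to use the resulting innovations as an independent generator. For glassy models this procedure is predicted to run into a discontinuous phase transition strictly inside the non-reconstruction phase \cite{GDKZ23}. We instead cut the edges of the Cayley tree, a few at a time, until the coordinates are independent. Cutting increases entropy, so it must be paid for with outside randomness. Writing $X$ for the given action and $\bB(t)$ for the Bernoulli shift of base entropy $t$, the outcome is an isomorphism
\begin{equation}\label{eq:stable}
X\times\bB(a)\cong\bB(b)
\end{equation}
in which $a$ may be large. The main problem is to cancel $\bB(a)$.

For this we pass to the groupoid setting of \cite{Bo14}. We take the product of $X$ with an auxiliary Bernoulli shift $W$ and regard the result as a class-bijective extension of the orbit equivalence relation of $W$. This relation contains many forests besides the Cayley tree, and each of them carries its own copy of the process. By repeatedly cutting a few edges and reconnecting the loose ends in a new way, we move from the Cayley tree to a forest that splits into $n$ invariant pieces of measure $1/n$. The randomness spent on each cut is recovered when the ends are reconnected. Each piece needs only $O(1/n)$ outside entropy, and the same supply can serve the pieces one after another. This shows that $X\times\bB(\epsilon)$ is Bernoulli for every $\epsilon>0$. This part of the argument (Theorem \ref{thm:cancel}) does not use the Markov property. Finally we find the remaining factor $\bB(\epsilon)$ inside $X$ itself.

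Several ingredients have earlier sources. Applying a theorem about $\Z$-actions along the orbits of an element of the full group is in the spirit of \cite{St75,RW00}. Our coupling is a block version of disagreement percolation \cite{BM94}, and its convergence uses Dobrushin's contraction argument \cite{Do70}. The linearization in \S\ref{sec:estimates} is familiar from robust reconstruction \cite{JM04}; for related estimates in the context of sampling algorithms see \cite{Sa26}. Rewirings that preserve orbits were used for the orbit equivalence problem in \cite{Bo17}, whereas ours pass to subrelations. Reusing one stabilizing factor many times is modeled on Lam's theorem on sums of stably free modules \cite{La76}.

\subsection{Organization}
In \S\ref{sec:fields} we reduce to Markov chains and give examples. Section \ref{sec:extensions} treats extensions that are Bernoulli up to a small stabilization, and \S\ref{sec:forests} defines processes indexed by forests. Two estimates for Markov chains are proved in \S\ref{sec:estimates} and used in \S\ref{sec:cutting} to cut edges. The cancellation theorem is proved in \S\ref{sec:rewiring}, which can be read directly after \S\ref{sec:forests}. The proof of Theorem \ref{thm:main} is completed in \S\ref{sec:proof}.

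\section{Markov chains and Markov random fields}\label{sec:fields}

Let $S=\{s_1^{\pm1},\dots,s_r^{\pm1}\}$. The Cayley tree has an edge labeled $i$ from $g$ to $gs_i$. We write $|g|$ for word length, $B_n$ for the ball of radius $n$ about $e$, and $G_s$ for the set of reduced words beginning with $s\in S$. The shift is $(gx)_h=x_{g^{-1}h}$. A \emph{block factor} of $\mu$ is its image under a continuous equivariant map to a shift over a finite alphabet. Tail triviality and summability of correlations pass to block factors. We call $\mu$ \emph{good} if it satisfies the hypotheses of Theorem \ref{thm:main}.

An invariant measure is a \emph{Markov chain} if the restrictions of $x$ to the branches $G_s$, $s\in S$, are conditionally independent given $x_e$. The next lemma is standard; compare \cite[Chapter 12]{Ge88}.

\begin{lem}\label{lem:recode}
Every good measure is measurably conjugate to a good Markov chain.
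\end{lem}

\begin{proof}
Let $k$ be as in the definition of a Markov random field and let $n>k$. The sets $G_s\cap B_n\setminus B_k$ are more than $k$ apart. So the restrictions of $x$ to them are conditionally independent given the restriction of $x$ to $B_k\cup(G\setminus B_n)$. Since $x_{B_k}$ takes finitely many values and the tail is trivial, the conditioning $\sigma$-algebras decrease to $\sigma(x_{B_k})$ as $n\to\infty$. Hence the branches are conditionally independent given $x_{B_k}$. As $gB_k\subset G_s\cup B_k$ for $g\in G_s$, the block factor $y_g=(x_{gh})_{h\in B_k}$ is a Markov chain.
\end{proof}

For a Markov chain let $\pi$ be the law of $x_e$. We discard states of probability zero, so that $\pi>0$. Put $P_g(a,b)=\mu(x_g=b\,|\,x_e=a)$. Let $\rho(g)$ be the norm of $P_g$ as an operator on the functions of $\pi$-mean zero, with the supremum norm. By the Markov property, correlations are summable if and only if $\sum_g\rho(g)<\infty$. In that case
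$$\sigma_k:=\sum_{|g|=k}\rho(g)\longrightarrow0\qquad(k\to\infty).$$

\subsection{Examples}

\begin{example}
Suppose every $P_s$ equals one reversible matrix, and let $\theta$ be the norm of this matrix on the mean-zero part of $L^2(\pi)$. Correlations are summable exactly when $(2r-1)\theta<1$. So every non-reconstructible chain with $(2r-1)\theta<1$ is Bernoulli.
\end{example}

\begin{example}[The three-spin model]\label{ex:3spin}
Let $G$ be free on $a_1,b_1,\dots,a_k,b_k$. The triples $\{g,ga_j,gb_j\}$ form a hypertree in which each vertex lies in $3k$ triples. Fix $0\le\theta<1$. Choose $x_e\in\{\pm1\}$ uniformly and proceed outward. When one spin $x_u$ of a triple $\{u,v,w\}$ is known, choose $(x_v,x_w)$ with probability $(1+\theta x_ux_vx_w)/4$. The result is an invariant Markov random field $\mu_\theta$.

Any two spins of a triple are independent. It follows that, for a finite set $\Lambda$, the restrictions $x_\Lambda$ and $x_{g\Lambda}$ are independent for all but finitely many $g$. So correlations are summable for every $\theta$, and $\mu_\theta$ is Bernoulli whenever it is tail trivial.

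This range extends well past uniqueness of the Gibbs measure. The map $h\mapsto(3k-1)\tanh^{-1}(\theta\tanh^2h)$ has a positive fixed point when $(3k-1)\theta\ge2$, and this gives a second Gibbs measure. On the other hand, let $q_n$ be the second moment of the conditional mean of a spin given its descendants at depth $n$. Subadditivity of $\chi^2$-information for symmetric binary channels gives $q_{n+1}\le(3k-1)\theta^2q_n^2$. So the tail is trivial at least when $(3k-1)\theta^2<1$.
\end{example}

\section{Extensions and their overhead}\label{sec:extensions}

All actions are probability-measure-preserving actions of $G$, and null sets are ignored. For $0\le t<\infty$ let $\bB(t)$ be a Bernoulli shift of base entropy $t$. We use the following known results.
\begin{enumerate}
\item[(B1)] The isomorphism class of $\bB(t)$ depends only on $t$ \cite{Or70,St75}. So $\prod_n\bB(t_n)\cong\bB(\sum_nt_n)$ when the sum is finite.
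\item[(B2)] If $t>0$ then $\bB(t)$ factors onto every Bernoulli shift over $G$, including those with non-atomic base \cite{Bo11}.
\item[(B3)] Fix a sofic approximation to $G$. For actions $Y$ with a finite generating partition, sofic entropy $h(Y)\in\{-\infty\}\cup[0,\infty)$ is a conjugacy invariant. Moreover $h(\bB(t))=t$ and $h(Y\times\bB(t))=h(Y)+t$ \cite{Bo10b}.
\end{enumerate}

In this section $Y$ is essentially free and ergodic. We identify $G$ with the orbit of $y\in Y$ by $g\mapsto g^{-1}y$. Thus $Y\times\bB(t)$ is obtained by placing i.i.d.\ labels on the points of the orbit. More generally, let $\kappa$ be a measurable map from $Y$ to the probability vectors on a finite set. Placing independent labels on the points $v$ of the orbit, with law $\kappa(v)$ at $v$, defines an \emph{independent extension} of $Y$. Its \emph{entropy} is $\int H(\kappa(y))\,dy$.

\begin{lem}\label{lem:independent}
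An independent extension of entropy $t$ is isomorphic over $Y$ to $Y\times\bB(t)$.
\end{lem}

\begin{proof}
The full group of the orbit relation of $Y$ contains an ergodic transformation $T$ \cite[\S3]{Ke10}. By Dye's theorem we may take $T$ to have zero entropy. The labels at the points $T^ny$, $n\in\Z$, are conditionally independent given $y$. So they form a relatively very weak Bernoulli process over $(Y,T)$, of relative entropy $t$. By Thouvenot's relative isomorphism theorem \cite{Th75,Ki84}, such an extension is isomorphic over $(Y,T)$ to the product with a Bernoulli $\Z$-shift of entropy $t$. Apply this isomorphism separately on each $T$-orbit inside a $G$-orbit.
\end{proof}

\begin{defn}
An extension $Z\to Y$ has \emph{overhead at most $c$} if $Z\times\bB(s)\cong Y\times\bB(s')$ over $Y$ for some $s,s'\le c$.
\end{defn}

In this case $Z$ is also free and ergodic. If $Y_{n+1}\to Y_n$ has overhead at most $c_n$ for each $n\ge0$, then the inverse limit has overhead at most $\sum_nc_n$ over $Y_0$. Indeed, composing the given isomorphisms produces isomorphisms $Y_n\times\prod_{j<n}\bB(s_j)\cong Y_0\times\prod_{j<n}\bB(s'_j)$ which are compatible as $n$ varies.

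The next lemma allows the labels to depend weakly on one another. For a probability vector $K$ on an ordered finite set, let $\Phi(K,\cdot)$ be its quantile function on $[0,1]$. If the set has at most $N$ elements and $U$ is uniform on $[0,1]$, then
\begin{equation}\label{eq:quantile}
\PP\big(\Phi(K,U)\ne\Phi(K',U)\big)\le N\|K-K'\|_1 .
\end{equation}

\begin{lem}\label{lem:sampling}
Fix $N$. Suppose that the following are assigned to each orbit of $Y$ in a measurable way: a linearly ordered subset $I$ of the orbit; nonempty sets $A_p\subset\{1,\dots,N\}$ for $p\in I$; and, for $\xi\in\prod_qA_q$, probability vectors $K_p(\xi)$ on $A_p$ that depend only on $(\xi_q)_{q<p}$. Suppose that
$$\|K_p(\xi)-K_p(\xi')\|_1\le\sum_qc(p,q)\,1[\xi_q\ne\xi'_q],\qquad \sum_qc(p,q)\le\frac1{2N}.$$
Let $U_p$ be i.i.d.\ uniform variables. Then, given $y$, the equations
\begin{equation}\label{eq:system}
\xi_p=\Phi(K_p(\xi),U_p)\qquad(p\in I)
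\end{equation}
have an almost surely unique solution in which each $\xi_p$ is a function of $(U_q)_{q\le p}$. The extension $(y,\xi)\mapsto y$ has overhead at most $\int_{\{y\in I\}}(3+2\log|A_y|)\,dy$.
\end{lem}

\begin{proof}
Put $\xi^0_p=\min A_p$ and $\xi^{n+1}_p=\Phi(K_p(\xi^n),U_p)$. The vectors $K_p(\xi^n)$ are independent of $U_p$. So \eqref{eq:quantile} and induction give
$$\PP(\xi^{n+1}_p\ne\xi^n_p\,|\,y)\le2^{-n}.$$
Hence $\xi^n$ converges almost surely to a solution $\xi$. The same contraction estimate gives uniqueness.

Let $Z$ be the action generated by $(y,\xi)$ and $\widehat Z$ the one generated by $(y,\xi^1,\xi^2,\dots)$. By induction on $n$, the $U_p$ are conditionally independent given $(y,\xi^1,\dots,\xi^n)$, each being uniform on an interval. So adjoining $\xi^{n+1}$ is an independent extension. The conditional entropy of $\xi_p^1$ is at most $\log|A_p|$. For $n\ge1$, that of $\xi_p^{n+1}$ is at most $H(2^{-n},1-2^{-n})+2^{-n}\log|A_p|$. These bounds add up to less than $3+2\log|A_p|$. By Lemma \ref{lem:independent}, $\widehat Z\cong Y\times\bB(s')$ over $Y$, with $s'$ at most the stated integral.

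Next we show that the $U_p$ are conditionally independent given $(y,\xi)$. Fix $y$ and $p$. For $b\in A_p$, let $\xi^{(b)}$ solve the system obtained from \eqref{eq:system} by replacing the equation at $p$ with $\xi_p=b$. It is a function of $(U_q)_{q\ne p}$, and so is $K_p(\xi)$. By uniqueness, $\xi=\xi^{(\xi_p)}$. Therefore, given $\xi$ and $(U_q)_{q\ne p}$, the variable $U_p$ is uniform on $\{u:\Phi(K_p(\xi),u)=\xi_p\}$. This interval is determined by $(y,\xi)$, which proves the conditional independence.

Consequently, adjoining $\xi^1,\xi^2,\dots$ to $Z$ is again a sequence of independent extensions, with the same entropy bounds. So $\widehat Z\cong Z\times\bB(s)$ over $Z$, with $s$ at most the stated integral.
\end{proof}

\section{Processes indexed by forests}\label{sec:forests}

From now on $(W,\lambda)$ is the Bernoulli shift with base $[0,1]^{\N}$. We think of it as the product of independent \emph{layers}, numbered $0,1,2,\dots$.

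\begin{defn}
A \emph{forest} $F$ consists of a measurable vertex set $V\subset W$ and partial measurable injections $\varphi_1,\dots,\varphi_r$ of $V$ that move points within their $G$-orbits. We require that the multigraph with an edge labeled $i$ from $v$ to $\varphi_i(v)$ has no cycles. The forest is \emph{complete} if $V=W$ and every $\varphi_i$ is a bijection of $W$. For a measurable set $E$ of edges, $\lambda(E)$ is the sum over $i$ of the measure of the set of initial vertices of the edges of $E$ labeled $i$.
\end{defn}

The labels identify each tree of $F$ with a subtree of the Cayley tree, uniquely up to translation. Let $\mu$ be an invariant measure on $A^G$ and $X=(A^G,\mu)$. We define $X^F$ to be the space of pairs $(w,x)$, where $w\in W$ and $x\in A^{V\cap Gw}$. Given $w$, the restrictions of $x$ to the trees of $F$ are independent, and each has as its law the corresponding marginal of $\mu$. We denote this conditional law by $\mu_F$. The action is $g(w,x)=(gw,x)$. In the language of \cite{Bo14}, $X^F\to W$ is a class-bijective extension.

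The \emph{standard forest} $F_0$ is the complete forest with $\varphi_i(w)=s_i^{-1}w$. It satisfies $X^{F_0}\cong W\times X$ over $W$. If $F$ has no edges, then $X^F$ is an independent extension of $W$. If $\mu$ is mixing, then every $X^F$ is ergodic. Indeed, $F$ has bounded degree, so the $F$-distance from $w$ to $gw$ tends to infinity in probability as $g\to\infty$. Hence $X^F$ is mixing relative to $W$.

For extensions $Y,Y'$ of $W$, write $d(Y,Y')\le c$ if $Y\times\bB(s)\cong Y'\times\bB(s')$ over $W$ for some $s,s'\le c$. These bounds obey the triangle inequality.

\begin{defn}
The process $\mu$ is \emph{cuttable} if there is a constant $C$ such that
$$d(X^F,X^{F\setminus E})\le C\lambda(E)$$
for every forest $F$ and every measurable set $E$ of its edges.
\end{defn}

\section{Two estimates for Markov chains}\label{sec:estimates}

In this section and the next, $\mu$ is a good Markov chain. The first estimate says that a change of state can be absorbed within a bounded distance, at the cost of few new changes.

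\begin{lem}\label{lem:coupling}
For every $\eta>0$ there is $\ell\ge1$ with the following property. For all $s\in S$ and $a,a'\in A$, the laws of $x$ on $G_s\cap B_\ell$ given $x_e=a$ and given $x_e=a'$ have a coupling $\Gamma_{s,a,a'}$ under which the expected number of disagreements on the sphere of radius $\ell$ is at most $\eta$.
\end{lem}

\begin{proof}
For a signed measure $\nu$ of total mass zero on a finite power of $A$, let $\|\nu\|_*$ be the supremum of $\int\phi\,d\nu$ over all $\phi$ that are $1$-Lipschitz for the unnormalized Hamming metric. Note that $\|\nu\otimes\nu'\|_*\le\|\nu\|_*\|\nu'\|_1$ for any signed measure $\nu'$.

Let $K_{s,m}(a)$ be the law of $x$ on $\{g\in G_s:|g|=m\}$ given $x_e=a$. Let $\bar K_{s,m}$ be its $\pi$-average and put $D_{s,m}(a)=K_{s,m}(a)-\bar K_{s,m}$. Set
$$t_m=\max_{s,a}\|D_{s,m}(a)\|_1,\qquad w_m=\max_{s,a}\|D_{s,m}(a)\|_*.$$
Tail triviality implies $t_m\to0$. By the Markov property,
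$$K_{s,k+m}(a)=\EE\Big[\bigotimes_{(u,s')}\big(\bar K_{s',m}+D_{s',m}(x_u)\big)\,\Big|\,x_e=a\Big],$$
where $u\in G_s$, $|u|=k$, $s'\in S$ and $|us'|=k+1$. Expand the product and subtract the $\pi$-average over $a$. The term containing no $D$ cancels. A term containing one $D$ is the product of a probability measure with $\sum_b(P_u(a,b)-\pi(b))D_{s',m}(b)$, so its $\|\cdot\|_*$-norm is at most $2\rho(u)w_m$. The remaining terms have total norm at most $C_kt_mw_m$, where $C_k$ does not depend on $m$. Hence
$$w_{k+m}\le(4r\sigma_k+C_kt_m)\,w_m.$$
Choose $k$ with $4r\sigma_k<1/2$. Then $w_m\to0$. By Kantorovich duality, $K_{s,\ell}(a)$ and $K_{s,\ell}(a')$ have a coupling with expected Hamming distance at most $2w_\ell$. Extend it to $G_s\cap B_\ell$ by sampling the other coordinates conditionally.
\end{proof}

The second estimate concerns conditioning on well separated vertices. An \emph{$L$-pinning} is a pair $(P,z)$, where $P\subset G\setminus\{e\}$ and $z\in A^P$, such that distinct points of $P$ are at distance at least $L$ and no point of $P$ lies on the geodesic from $e$ to another. The points of $P$ are called \emph{pins}. For finite $P$, the \emph{message} of the pinning is the function
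$$m_{P,z}(a)=\frac{\mu(x_P=z\,|\,x_e=a)}{\mu(x_P=z)}.$$

\begin{lem}\label{lem:pins}
There are $L_0$ and $\omega:G\to(0,\infty)$ with $\sum_g|g|\,\omega(g)<\infty$ such that every finite $L_0$-pinning has $\mu(x_P=z)>0$, and any two of them satisfy
$$\|m_{P,z}-m_{P',z'}\|_\infty\le\sum_g\omega(g).$$
The last sum is over those $g$ which lie in exactly one of $P,P'$, or lie in both and have $z_g\ne z'_g$.
\end{lem}

\begin{proof}
Fix $k$ with $\sigma_k\le1/16$. Constants in $O(\cdot)$ depend only on $k$ and $\mu$. Let $(P,z)$ be a finite $L$-pinning, with $L$ large. Let $\cone(u)$ be the set of $g$ such that $u$ lies on the geodesic from $e$ to $g$. Let $M_u$ be the probability of the pins in $\cone(u)$ given $x_u$, divided by their unconditional probability. Then $M_u$ is nonnegative with $\pi$-mean one, so $M_u\le C_0:=1/\min\pi$. Let $d(u)$ be the distance from $u$ to $P\cap\cone(u)$.

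For $u\notin P$, let $N(u)$ be the set of points of $\cone(u)$ at distance $k$ from $u$, with one modification. If $\cone(u)$ contains a pin at distance less than $k$ from $u$, that pin replaces its descendants. The Markov property gives
\begin{equation}\label{eq:recursion}
M_u(a)=\frac1{Z_u}\,\EE\Big[\prod_{v\in N(u)}M_v(x_v)\,\Big|\,x_u=a\Big],\qquad Z_u=\EE\prod_{v\in N(u)}M_v(x_v).
\end{equation}

\noindent{\bf Claim 1}. If $L$ is large, then $Z_u\ge1/2$ and $\|M_u-1\|_\infty\le C_02^{-\lfloor d(u)/k\rfloor}$.

\begin{proof}[Proof of Claim 1]
We use induction, starting far from $e$. At most one $v\in N(u)$ has $d(v)<L/2-k$. So all factors in \eqref{eq:recursion} but one are within $\delta$ of $1$, where $\delta\to0$ as $L\to\infty$. The remaining factor is nonnegative with mean one, so $Z_u=1+O(\delta)$. This also shows that the pins in $\cone(u)$ have positive probability.

The bound on $M_u$ is trivial if $d(u)<k$. Otherwise let $\beta=\max_v\|M_v-1\|_\infty$. The product in \eqref{eq:recursion} equals $1+\sum_v(M_v(x_v)-1)+O(\delta\beta)$. Hence $\|M_u-1\|_\infty\le(\sigma_k+O(\delta))\beta\le\beta/2$. Since $d(v)\ge d(u)-k$ for all $v\in N(u)$, the claim follows.
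\end{proof}

Now delete one pin $g$. Let $n=\lfloor|g|/k\rfloor$, and let $u_i$ be the point at distance $ik$ from $e$ on the geodesic to $g$, for $0\le i\le n$. Let $\Delta_i$ be the supremum norm of the resulting change in $M_{u_i}$. Then $\Delta_n\le C_0$. For $i<n$, the only factor in \eqref{eq:recursion} for $u_i$ that changes is $M_{u_{i+1}}$. So $\Delta_i\le C_1\Delta_{i+1}$ for a constant $C_1\ge1$.

Put $\epsilon=1/(16|B_k|)$ and $\rho_i=\rho(u_i^{-1}u_{i+1})$. The change in $M_{u_{i+1}}$ has mean zero. So if all the other factors are within $\delta'$ of $1$, then $\Delta_i\le(\rho_i+O(\delta'))\Delta_{i+1}$. By Claim 1 there is $d_0$, independent of $L$, such that
$$\Delta_i\le(\rho_i+\epsilon)\Delta_{i+1}$$
unless $\cone(u_i)\setminus\cone(u_{i+1})$ contains a pin within distance $d_0$ of $u_i$. Different exceptional indices have different pins, so they are at least $(L-2d_0)/k$ apart. Each loses a factor of at most $C_1/\epsilon$. Taking $L=L_0$ large, we obtain
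$$\Delta_0\le\frac{C_0C_1}{\epsilon}\prod_{i<n}2(\rho_i+\epsilon)=:\frac{\omega(g)}2 .$$
Since $\sum_{|h|=k}2(\rho(h)+\epsilon)\le1/4$, the series $\sum_g|g|\,\omega(g)$ converges. To compare two pinnings, delete pins from each until their common part is reached.
\end{proof}

By Lemma \ref{lem:pins}, the message of an infinite $L_0$-pinning can be defined as a limit, and it obeys the same inequality. We increase $L_0$ so that $\sum_{|g|\ge L_0/2}\omega(g)\le1/2$.

Let $T$ be a subtree of the Cayley tree. A set $R\subset T$ is \emph{$L$-convex} if it contains every geodesic of length less than $L$ whose endpoints lie in $R$. Equivalently, its connected components, which we call \emph{clusters}, are at distance at least $L$ from one another. A configuration $z\in A^R$ is \emph{legal} if its restriction to each edge of $R$ has positive probability.

Let $R$ be $L_0$-convex and let $(u,v)$ be a directed edge with $u\notin R$. Consider the paths that start with $(u,v)$ and stop at their first point of $R$. Their endpoints, with the values given by $z$, form an $L_0$-pinning as seen from $u$. Let $m_{uv}$ be its message. A finite subtree $\Lambda\subset T\setminus R$ is \emph{clear} if, for each edge $(u,v)$ leaving $\Lambda$, either $v\in R$ or all of these pins are at distance at least $L_0/2$ from $u$. In the second case $1/2\le m_{uv}\le3/2$.

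\begin{lem}\label{lem:conditioning}
Let $R\subset T$ be $L_0$-convex and let $z\in A^R$ be legal. As $T'$ increases to $T$ through finite subtrees, the laws of $x_T$ given $x=z$ on $R\cap T'$ converge weak* to a measure $\mu^{R,z}$. For clear $\Lambda$,
\begin{equation}\label{eq:conditional}
\mu^{R,z}(x_\Lambda=\xi)\ \propto\ \mu(x_\Lambda=\xi)\prod_{(u,v)\text{ leaving }\Lambda}m_{uv}(\xi_u).
\end{equation}
If $L_0$-convex sets $R_j$ increase to $R$, then $\mu^{R_j,z}\to\mu^{R,z}$.
\end{lem}

\begin{proof}
Let $J$ be a component of $T\setminus R$ and let $\partial J\subset R$ be the set of its neighbors. Seen from any vertex of $J$, the set $\partial J$ is an $L_0$-pinning. Suppose first that $R$ is finite. Lemma \ref{lem:pins} and the Markov property show that $\mu(x_R=z)>0$, that the components $J$ are conditionally independent, and that \eqref{eq:conditional} holds.

For general $R$, the right side of \eqref{eq:conditional} has positive total mass. Indeed, the finitely many pins adjacent to $\Lambda$ have positive probability, and the other messages are at least $1/2$. If $R_j\uparrow R$, the messages converge by Lemma \ref{lem:pins}. It remains to observe that every finite subtree of $J$ lies in a clear one. To get one, add the interiors of the geodesics from it to the points of $\partial J$ at distance less than $L_0/2$.
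\end{proof}

Suppose $R^+\supset R$ is also $L_0$-convex. By the last assertion of the lemma and martingale convergence, the conditional law of $\mu^{R,z}$ given $x_{R^+}$ is $\mu^{R^+,x}$. For a forest $F$ we define $\mu_F^{R,z}$ by applying the lemma in each tree.

\section{Cutting edges}\label{sec:cutting}

This section is devoted to the following result.

\begin{thm}\label{thm:cut}
Every good Markov chain is cuttable.
\end{thm}

We couple samples of $\mu_F$ and $\mu_{F\setminus E}$ by revealing both of them on a sparse set, which grows until the two samples agree along its boundary.

\subsection{The constants}
For $g\in G_s$ with $|g|=\ell$ put
$$\alpha(g)=t+\max_{a,a'}\Gamma_{s,a,a'}(x_g\ne x'_g).$$
By Lemma \ref{lem:coupling} we can choose $\ell$, and then $0<t<1$, so that
\begin{equation}\label{eq:alpha}
\sum_{|g|=\ell}\alpha(g)\le1/4.
\end{equation}
Next choose $L\ge L_0+2\ell+2$ so large that $\delta:=\sum_{|g|\ge L-2\ell}\omega(g)$ satisfies
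\begin{equation}\label{eq:L}
\Big(\frac{1-\delta}{1+\delta}\Big)^{|B_{\ell+1}|}\ge1-t.
\end{equation}
A large even number $D\ge L$ is chosen in Lemma \ref{lem:small}.

A Borel graph of bounded degree has a Borel coloring with a number of colors that depends only on the degree bound \cite{KST99}. So $E$ is a union of boundedly many sets, in each of which distinct edges are at $F$-distance at least $D$. By the triangle inequality we may assume that $E$ itself has this property. Put $F'=F\setminus E$. Distances, clusters and convexity refer to $F$. A set that is $L_0$-convex for $F$ is also $L_0$-convex for $F'$.

\subsection{The exploration}
At each stage of the exploration we have a \emph{record}. It consists of $w\in W$, a set $R$ of revealed vertices in the orbit of $w$, two legal configurations $z,z'\in A^R$, and the history of the earlier stages. Let $Y$ be the action obtained by adjoining to the record a sample $x$ of $\mu_F^{R,z}$. Let $Y'$ be obtained by adjoining instead a sample $x'$ of $\mu_{F'}^{R,z'}$. At the start $R=\emptyset$, so that $Y=X^F$ and $Y'=X^{F'}$.

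The exploration proceeds in rounds. Each round enlarges $R$ to a set $R^+$ determined by the record. The components of $R^+\setminus R$ are the \emph{pieces} of the round.
\begin{itemize}
\item In the \emph{first round}, $R^+$ is the set of endpoints of edges of $E$. This set is $L$-convex. After the first round, the following two kinds of round alternate forever.
\item In a \emph{block round}, consider each edge $(u,v)$ with $u\in R$, $v\notin R$ and $z_u\ne z'_u$. Its \emph{block} is the set of vertices on the $v$ side of the edge that are within distance $\ell$ of $u$. We call $u$ the \emph{root} of the block. The set $R^+$ is the union of $R$ and all these blocks. Since $R$ is $L$-convex, the blocks are exactly the pieces, and $R^+$ is $(L-2\ell)$-convex.
\item In a \emph{closing round}, $R^+$ is the smallest $L$-convex set containing $R$.
\end{itemize}
Lemma \ref{lem:small} will show that the pieces of each closing round are finite.

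\begin{lem}\label{lem:round}
Suppose that the pieces of a round are finite. Then $z$ and $z'$ can be extended randomly and equivariantly to $R^+$ so that the new actions $Y^+,Y'^+$ satisfy the following.
\begin{enumerate}
\item They are extensions of $Y,Y'$ respectively, each with overhead at most $(3+2\log|A|)\,\PP(w\in R^+\setminus R)$.
\item In a block round, let $v_1,\dots,v_n$ lie in distinct blocks, with $v_j$ reached from the root of its block along a word $g_j$ of length $\ell$. Given the old record, the probability that $z_{v_j}\ne z'_{v_j}$ for all $j$ is at most $\prod_j\alpha(g_j)$.
\end{enumerate}
\end{lem}

\begin{proof}
In every round both $R$ and $R^+$ are $(L-2\ell)$-convex. So is the union of $R$ with any family of pieces. Indeed, a short geodesic with endpoints in this union stays in $R^+$. If it crossed an omitted piece, it would enter and leave that piece through $R$, contradicting the convexity of $R$.

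Divide the pieces into a sequence of \emph{batches}. Within a batch, all pieces have the same size and are at distance at least $M$ from one another, where $M$ depends on the size and is specified below. This is possible by \cite{KST99}. We reveal the batches one after another. By Lemma \ref{lem:conditioning} and the additivity of overhead under inverse limits, it suffices to treat one batch $I$. So let $R$ now include the earlier batches. Fix a Borel linear order on $W$, represent each piece by its least vertex, and order $I$ accordingly.

Let $p\in I$. Suppose that $z$ and $z'$ have been extended legally to some of the pieces preceding $p$. Let $\nu_p$ and $\nu'_p$ be the resulting conditional laws of $x_p$ and $x'_p$. The piece $p$ is clear, so these laws are given by \eqref{eq:conditional}. (In the first round $p$ is an edge of $E$, and for $F'$ we apply the formula to each endpoint.) Thus $\nu_p$ is a law $Q_p$, determined by the values of $z$ next to $p$, reweighted by the messages along the edges that leave $R^+$ from $p$. These messages are within $\delta$ of $1$. The same holds for $\nu'_p$, with a law $Q'_p$.

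We define a coupling $\gamma_p$ of $\nu_p$ and $\nu'_p$. If $p$ is not a block, let $\gamma_p=\nu_p\otimes\nu'_p$. If $p$ is a block with root $u$, then $Q_p$ and $Q'_p$ are the laws of the chain on $p$ given $x_u=z_u$ and given $x_u=z'_u$. Let $\Gamma$ be the restriction to $p$ of the coupling from Lemma \ref{lem:coupling}. By \eqref{eq:L} there are probability vectors $\tilde\nu_p,\tilde\nu'_p$ with $\nu_p=(1-t)Q_p+t\tilde\nu_p$ and $\nu'_p=(1-t)Q'_p+t\tilde\nu'_p$. Let
$$\gamma_p=(1-t)\Gamma+t\,\tilde\nu_p\otimes\tilde\nu'_p.$$

For a finite set $I_0\subset I$, sample the pairs $(x_p,x'_p)$, $p\in I_0$, in order. At each step use $\gamma_p$, computed from the earlier pieces of $I_0$. This gives a coupling $\gamma^{I_0}$ of the marginals of $\mu_F^{R,z}$ and $\mu_{F'}^{R,z'}$ on $\bigcup I_0$. It satisfies the bound in (2).

We now let $I_0$ increase to $I$. Work over $Y$, so that all of $x$ is known. Let $A_p$ be the support of $Q'_p$. For $\xi\in\prod_qA_q$ put
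$$K_p(\xi)=\gamma_p(x_p,\cdot)/\nu_p(x_p),$$
computed with the values $(x_q,\xi_q)$ on all pieces $q<p$. There are only finitely many possibilities for $Q_p$ and $Q'_p$ within a batch. So $K_p$ is a Lipschitz function of the messages, with a constant that depends only on the size of the pieces.

Changing the values on a piece $q$, or omitting $q$, affects only those pins whose geodesic from $p$ meets $q$. A geodesic of length $n$ meets at most $n$ pieces other than $p$. So by Lemma \ref{lem:pins}, the effect of $q$ on $K_p$ is bounded by numbers $c(p,q)$ with
$$\sum_qc(p,q)\le C'\sum_{|g|\ge M}|g|\,\omega(g),$$
where $C'$ depends only on the size. Choose $M$ so that Lemma \ref{lem:sampling} applies, with $N=|A|^{|p|}$. Let $\xi$ be the resulting solution.

The finite procedure can be run with the same $x$ and the same variables $U_p$. Its output $\xi^{I_0}$, together with $x$, has law $\gamma^{I_0}$ on $\bigcup I_0$. Let $e_p$ be the probability that $\xi^{I_0}_p\ne\xi_p$, given the point of $Y$, and put $e_p=1$ for $p\notin I_0$. Then $e_p\le N\sum_qc(p,q)e_q$ for $p\in I_0$. Hence $\bar e:=\sup_p\limsup_{I_0\uparrow I}e_p$ satisfies $\bar e\le\bar e/2$, so $\bar e=0$. Thus, given the old record, the law of $(x,\xi)$ on $\bigcup I$ is $\lim\gamma^{I_0}$.

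Extend $z$ by $x$ and $z'$ by $\xi$. Then (2) holds. The solution $\xi$ depends on $x$ only through its restriction to $\bigcup I$. So, given the new record, $x$ has law $\mu_F^{R\cup\bigcup I,z}$. This identifies $Y^+$ with the extension in Lemma \ref{lem:sampling}, and (1) follows for $Y^+$. Now exchange the roles of $F$ and $F'$. The couplings $\gamma^{I_0}$ do not change, so we obtain the same law for the new record. Hence (1) also holds for $Y'^+$.
\end{proof}

\subsection{The revealed set is small}

\begin{lem}\label{lem:hull}
In a closing round, every $v\in R^+\setminus R$ lies in a subtree of $R^+$ which, for some $k\ge2$, has at most $kL$ edges and meets $k$ distinct clusters of $R$. If the piece containing $v$ is infinite, then $k$ can be taken arbitrarily large.
\end{lem}

\begin{proof}
Let $J$ be a component of the complement of $R$. Its neighbors $\partial J$ lie in distinct clusters of $R$. Given a finite set $P\subset\partial J$, start with the partition of $P$ into points. Repeatedly merge two parts whose spanned subtrees are at distance less than $L$. By induction, a part with $k$ points spans at most $(k-1)L$ edges. When the process stops, the union of the spanned subtrees is the smallest $L$-convex set containing $P$.

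The union $\widehat J\subset J\cup\partial J$ of these sets over all finite $P$ is $L$-convex. The set $R\cup\bigcup_J\widehat J$ is also $L$-convex, because any gap that a geodesic crosses in this set lies in a single $J$ and has its endpoints in $\widehat J$. So this set is $R^+$. Therefore every finite connected subset of the piece containing $v$ lies in one of the spanned subtrees above. Both assertions follow.
\end{proof}

\begin{lem}\label{lem:small}
If $D$ is large enough, then almost surely all pieces of all rounds are finite, and the union $R_\infty$ of the revealed sets satisfies $\PP(w\in R_\infty)\le4|B_\ell|\,\lambda(E)$.
\end{lem}

\begin{proof}
Call a revealed vertex a \emph{source} if it is an endpoint of an edge of $E$, or was added in a closing round, or lies in a block at distance $\ell$ from the root and has $z\ne z'$. The root of every block is a source. Every revealed vertex is within distance $\ell$ of a source in its own cluster.

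We record how a source arose by a \emph{diagram}. Diagrams are finite objects drawn in the Cayley tree. Each has a top vertex and a weight, and they are defined recursively as follows.
\begin{enumerate}
\item[(a)] A single vertex is a diagram of weight $1$, called a \emph{leaf}.
\item[(b)] Given a diagram with top $u$ and a word $g$ of length $\ell$, adding the \emph{link} from $u$ to $ug$ gives a diagram with top $ug$. The weight is multiplied by $\alpha(g)$.
\item[(c)] A \emph{junction} of order $k\ge2$ with top $v$ consists of a subtree containing $v$ with at most $kL$ edges, a set of $k$ of its vertices, and for each of these a diagram whose top is within distance $\ell$ of it. The weight is the product of the $k$ weights.
\end{enumerate}
Given $v$, there are at most $C_2^k$ choices for the subtree, the $k$ vertices and the $k$ tops in (c). Here $C_2$ depends only on $r$, $\ell$ and $L$.

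Using the edge labels, we may place a diagram in $F$ wherever it fits. It \emph{occurs} there if two conditions hold. First, its leaves are endpoints of distinct edges of $E$. Second, its links belong to distinct revealed blocks, each link running from the root to a vertex where $z\ne z'$. Each block is revealed at most once. So Lemma \ref{lem:round}(2), applied round by round, shows that given $w$ the probability of occurrence is at most the weight.

\medskip
\noindent{\bf Claim 1}. Every source is the top of an occurring diagram contained in its cluster.

\begin{proof}[Proof of Claim 1]
We use induction on the round. For the first round use (a). For a block round apply (b) to the diagram of the root. For a closing round use (c) and Lemma \ref{lem:hull}. The $k$ diagrams being joined lie in distinct clusters, so they share no block and no edge of $E$.
\end{proof}

\noindent{\bf Claim 2}. If $D$ is large, then the diagrams with top $e$ whose leaves are at mutual distance at least $D$ have total weight at most $2$.

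\begin{proof}[Proof of Claim 2]
By \eqref{eq:alpha}, the diagrams with one leaf have total weight at most $4/3$. Consider a diagram as in the claim with $n\ge2$ leaves and $j$ links. The orders of its junctions add up to at most $2n$. So its leaves lie in a connected graph with at most $j\ell+2n(L+\ell)$ edges. Any such graph has at least $nD/2$ edges. Hence $j\ge nM_0$, where $M_0=(D/2-2(L+\ell))/\ell$.

Put $\zeta=2^{-M_0}$. Let $y_h$ be the sum of $2^j\zeta^n$ times the weight, taken over all diagrams with top $e$ and recursion depth at most $h$. Then $y_0=\zeta$ and
$$y_{h+1}\le\zeta+\tfrac12y_h+\sum_{k\ge2}(C_2y_h)^k.$$
If $D$ is large, induction gives $y_h\le4\zeta\le1/2$ for all $h$. The diagrams under consideration have $2^j\zeta^n\ge1$, so their total weight is at most $1/2$.
\end{proof}

Suppose the exploration has been defined up to the start of a closing round. If some piece of that round is infinite, then by Lemma \ref{lem:hull} each of its vertices is the top of infinitely many occurring diagrams. These involve only blocks that have already been revealed. By Claim 2 this has probability zero. So the exploration can always be continued.

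Finally, let each occurring diagram send unit mass from a distinguished leaf to its top. By Claim 2, each endpoint of an edge of $E$ sends expected mass at most $2$, and no other vertex sends any. By Claim 1 each source receives mass at least $1$. Since the orbit relation preserves the measure, the probability that $w$ is a source is at most $4\lambda(E)$. The bound on $R_\infty$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cut}]
Let $Y_\infty$ and $Y'_\infty$ be the inverse limits over all rounds. By Lemmas \ref{lem:round} and \ref{lem:small}, they are extensions of $X^F$ and $X^{F'}$, each with overhead at most $4|B_\ell|(3+2\log|A|)\lambda(E)$. By Lemma \ref{lem:conditioning}, given the final record, $x$ and $x'$ have laws $\mu_F^{R_\infty,z}$ and $\mu_{F'}^{R_\infty,z'}$.

If $u\in R_\infty$ has a neighbor outside $R_\infty$, then $z_u=z'_u$, since otherwise a block round would have revealed that neighbor. Also, every edge of $E$ has both endpoints in $R_\infty$. So the two conditional laws coincide outside $R_\infty$. Therefore $Y_\infty\cong Y'_\infty$ over $W$, which proves the theorem.
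\end{proof}

\section{Rewiring and cancellation}\label{sec:rewiring}

In this section $\mu$ is an arbitrary invariant measure on $A^G$ and $X=(A^G,\mu)$.

\begin{thm}\label{thm:cancel}
If $\mu$ is cuttable, then $X\times\bB(\epsilon)$ is Bernoulli for every $\epsilon>0$.
\end{thm}

The geometric input is the following proposition.

\begin{prop}\label{prop:rewire}
Let $n\ge1$ and $0<q<1$. There are a partition $W=V_1\sqcup\dots\sqcup V_n$ into sets of equal measure and complete forests $F_0,F_1,\dots,F_m$ such that
\begin{enumerate}
\item $F_0$ is the standard forest;
\item $F_k$ is obtained from $F_{k-1}$ by replacing a set of edges of measure at most $q$;
\item the edges of $F_m$ that join different parts have measure at most $q$.
\end{enumerate}
\end{prop}

\begin{proof}
The only difficulty is to avoid creating cycles. We first build an unlimited supply of new edges.

For $k\ge1$ let $C_k$ be the set of $w$ whose $k$-th layer is less than $q$ at the identity. Put $Z_-=C_1$. Let $\tau$ be the restriction of $w\mapsto s_1^{-1}w$ to $Z_-$, and put $Z_+=\tau(Z_-)$. Remove the edges $(v,\tau v)$ from $F_0$, and write $[v]$ for the tree of the remaining forest that contains $v$. Note that $[s_2v]=[v]$. Let $\psi_\pm$ be the first return map of $s_2$ to $Z_\pm$. Define aperiodic transformations of $Z_+$ by
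$$\chi=\tau\psi_-\tau^{-1},\qquad u_k=\chi^k\psi_+\chi^{-k}\quad(k\ge1).$$

\noindent{\bf Claim 1}. The multigraph on the classes $[v]$, with an edge from $[b]$ to $[u_kb]$ for each $k\ge1$ and $b\in Z_+$, has no cycles.

\begin{proof}[Proof of Claim 1]
Contracting each class in an orbit turns the Cayley tree into a tree $\mathcal T$. It has one edge $e_b$ from $[\tau^{-1}b]$ to $[b]$ for each $b\in Z_+$ in the orbit. Call a pair $(b,c)$ a \emph{$\chi$-move} if $c=\chi^jb$ for some $j\ne0$. Then $b\ne c$ and $[\tau^{-1}b]=[\tau^{-1}c]$. So $e_b^{-1}e_c$ is a reduced path in $\mathcal T$ from $[b]$ to $[c]$. Concatenating such paths proves the following statement.
\begin{itemize}
\item[$(*)$] If $(b_1,c_1),\dots,(b_l,c_l)$ are $\chi$-moves, $l\ge1$, with $[c_i]=[b_{i+1}]$ and $c_i\ne b_{i+1}$ for all $i<l$, then $[b_1]\ne[c_l]$.
\end{itemize}

A nonempty reduced path in our multigraph is a sequence of steps from $b_i$ to $c_i=u_{k_i}^{\pm1}b_i$, with $[c_i]=[b_{i+1}]$. If $k_i=k_{i+1}$ and $c_i=b_{i+1}$, then the two steps have the same sign, and we combine them. So we may assume that $c_i=u_{k_i}^{j_i}b_i$ with $j_i\ne0$, and that $c_i=b_{i+1}$ only when $k_i\ne k_{i+1}$.

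The $i$-th step consists of a $\chi$-move with exponent $-k_i$, a jump by $\psi_+^{j_i}$ to a different point of the same class, and a $\chi$-move with exponent $k_i$. When $c_i=b_{i+1}$, the two adjacent $\chi$-moves combine into one, with exponent $k_i-k_{i+1}\ne0$. Now $(*)$ shows that the path is not closed.
\end{proof}

Choose the partition to depend only on layer $0$. We construct $F_k$ by induction so that it depends only on layers $0,\dots,k$. Every edge of $F_k$ will be either \emph{old}, meaning that it belongs to $F_0$ and has not yet been replaced, or \emph{new}. Every new edge will have both endpoints in the same part.

Let $i\in\{1,\dots,r\}$ be congruent to $k$ modulo $r$, and let $\varphi$ be the $i$-th bijection of $F_{k-1}$. Let $O$ be the set of initial vertices of its old edges. Since $\varphi$ preserves the measure and new edges preserve the parts, we have $\lambda(O\cap V_j)=\lambda(O\cap\varphi^{-1}V_j)$ for all $j$. Put $T=O\cap C_k$. The set $C_k$ is independent of the earlier layers, so
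$$\lambda(T\cap V_j)=\lambda(\varphi(T)\cap V_j),\qquad\lambda(T)\le q=\lambda(Z_+).$$

The generator $s_2$ acts ergodically on the product of layers $0,\dots,k$. So there are an injection $\beta:T\to Z_+$ and bijections $\beta_j:u_k\beta(T\cap V_j)\to\varphi(T)\cap V_j$ which move points along $s_2$-orbits and depend only on these layers. Define $F_k$ by replacing $\varphi$ with $\beta_ju_k\beta$ on $T\cap V_j$, for each $j$.

The new edge at $v\in T$ joins $[\beta v]$ to $[u_k\beta v]$. So distinct new edges correspond to distinct edges of the multigraph in Claim 1. The step $k=1$ removes exactly the edges $(v,\tau v)$, so from then on every old edge lies within a class. Hence $F_k$ has no cycles, and it is a complete forest. After $rl$ steps the old edges have measure $r(1-q)^l$, which is at most $q$ for large $l$.
\end{proof}

\begin{lem}\label{lem:monotone}
Let $F$ be a forest, possibly with no vertices. If $X^F\times\bB(s)\cong W\times\bB(t)$ over $W$, then $s\le t$.
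\end{lem}

\begin{proof}
Let $\delta>0$. Pull the isomorphism back along a factor map $\bB(\delta)\to W$, which exists by (B2). We obtain $Y\times\bB(s)\cong\bB(\delta+t)$, where $Y$ is the pull-back of $X^F$ and has a finite generating partition. By (B3), $h(Y)+s=\delta+t$. So $h(Y)\ge0$ and $s\le\delta+t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cancel}]
Let $C$ be the constant in the definition of cuttability. Cut all edges of the standard forest, and pull the resulting isomorphism back along a factor map $\bB(1)\to W$. This gives $a,b<\infty$ with $X\times\bB(a)\cong\bB(b)$, as in \eqref{eq:stable}. Each tree of a complete forest is a copy of the whole Cayley tree. So we can apply this equivariant map on each tree, and we obtain
\begin{equation}\label{eq:complete}
X^F\times\bB(a)\cong W\times\bB(b)\quad\text{over $W$, for every complete forest $F$.}
\end{equation}

Let $\epsilon>0$. Choose $q$ and $n$ with $2Cq\le\epsilon$ and $Cr/n\le\epsilon$, and apply Proposition \ref{prop:rewire}. All isomorphisms in the next two claims are over $W$.

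\medskip
\noindent{\bf Claim 1}. $X^{F_0}\times\bB(\epsilon)\cong X^{F_m}\times\bB(\epsilon)$.

\begin{proof}[Proof of Claim 1]
Compare $F_{k-1}$ and $F_k$ with their common subforest. This gives $s,s'\le\epsilon$ with $X^{F_{k-1}}\times\bB(s)\cong X^{F_k}\times\bB(s')$. Multiplying by $\bB(a)$ and using \eqref{eq:complete}, we get $W\times\bB(b+s)\cong W\times\bB(b+s')$. By Lemma \ref{lem:monotone}, $s=s'$. So $X^{F_{k-1}}\times\bB(\epsilon)\cong X^{F_k}\times\bB(\epsilon)$ for every $k$.
\end{proof}

Let $F^j$ be the restriction of $F_m$ to $V_j$, and let $F^*$ be the union of the $F^j$.

\medskip
\noindent{\bf Claim 2}. $X^{F^*}\times\bB(\epsilon)\cong W\times\bB(t)$ for some $t$.

\begin{proof}[Proof of Claim 2]
The edges of $F^j$ have measure at most $r/n$. Cutting them all and using Lemma \ref{lem:independent} gives $X^{F^j}\times\bB(\epsilon)\cong W\times\bB(t_j)$ for some $t_j$. By Lemma \ref{lem:monotone}, $t_j\ge\epsilon$. So
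$$X^{F^j}\times\bB(\epsilon)\cong W\times\bB(t_j-\epsilon)\times\bB(\epsilon).$$
Now $X^{F^*}$ is the relatively independent product of $X^{F^1},\dots,X^{F^n}$ over $W$. Apply the displayed isomorphisms one after another, passing the factor $\bB(\epsilon)$ from each to the next.
\end{proof}

Since $d(X^{F_m},X^{F^*})\le Cq\le\epsilon$, the two claims give
$$W\times X\times\bB(2\epsilon)\cong W\times\bB(t')$$
over $W$, for some $t'$. Pulling back along a factor map $\bB(\epsilon)\to W$ shows that $X\times\bB(3\epsilon)$ is Bernoulli. As $\epsilon$ is arbitrary, the theorem is proved.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to split a Bernoulli factor off $X$ without leaving the class of good measures.

\begin{lem}\label{lem:split}
Let $\mu$ be a good Markov chain with at least two states. Then $X\cong X_1\times\bB(\eta)$ for some $\eta>0$, where $X_1=(A^G,\mu_1)$ and $\mu_1$ is good.
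\end{lem}

\begin{proof}
By tail triviality, for large $j$ the laws of $x$ on the sphere of radius $j$, given two different values of $x_e$, have a common atom. So there are distinct legal patterns $u,u'$ on $B_j$ that agree on this sphere.

Let $m>j$, let $U$ be a legal pattern on $B_m$ extending $u$, and let $U'$ be obtained from $U$ by replacing $u$ with $u'$. Say that $x$ has an \emph{occurrence} at $g$ if $(x_{gh})_{h\in B_m}\in\{U,U'\}$. To \emph{flip} the occurrence is to exchange these two patterns. Call $g$ \emph{marked} if there is an occurrence at $g$, and neither $x$ nor its flip at $g$ has another occurrence within distance $4m$ of $g$.

\medskip
\noindent{\bf Claim 1}. For suitable $m$ and $U$, the vertex $e$ is marked with positive probability.

\begin{proof}[Proof of Claim 1]
Suppose that $x_{B_j}=u$ and that $e$ is not marked for the choice $U=x_{B_m}$. Then there is $g\in B_{4m}\setminus\{e\}$ such that
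\begin{equation}\label{eq:repeat}
x_{gh}=x_h\quad\text{for all $h\in B_m$ with $h,gh\notin B_j$.}
\end{equation}
It suffices to show that the probability that such a $g$ exists tends to $0$ as $m\to\infty$.

By Lemma \ref{lem:pins} there are $L_1$ and $\kappa<1$ with the following property. In a finite set of vertices at mutual distance at least $L_1$, any one coordinate takes any given value with conditional probability at most $\kappa$, given the others. Fix $g\ne e$. The distance from $h$ to $gh$ is at least $L_1$ unless $h$ is within distance $L_1$ of the axis of $g$. So all but $O(m)$ elements $h\in B_m$ satisfy this bound and have $h,gh\notin B_j$. Each pair $\{h,gh\}$ comes within distance $L_1$ of at most $4|B_{L_1}|$ other such pairs. So for large $m$ we can select $c|B_m|$ pairs whose points are all at mutual distance at least $L_1$, where $c>0$ does not depend on $g$ or $m$. Hence \eqref{eq:repeat} has probability at most $\kappa^{c|B_m|}$. Finally, $|B_{4m}|\kappa^{c|B_m|}\to0$.
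\end{proof}

\noindent{\bf Claim 2}. Flipping any set of marked vertices does not change the set of marked vertices.

\begin{proof}[Proof of Claim 2]
Being marked is a local condition and flips are involutions. So it suffices to show that a flip at one marked vertex $g$ leaves each marked vertex $h$ marked. This is clear for $h=g$. A flip at a marked vertex does not change the set of occurrences. If $h\ne g$, then $g$ and $h$ are more than $4m$ apart, so no ball of radius $m$ meets both $gB_j$ and $hB_j$. Therefore flipping at both $g$ and $h$ does not change the set of occurrences either. So $h$ stays marked.
\end{proof}

Let $y$ be obtained from $x$ by replacing $U'$ with $U$ at every marked vertex, and let $\mu_1$ be the law of $y$. Since $\mu_1$ is a block factor of $\mu$, it is tail trivial and has summable correlations. In particular it is mixing. It is nontrivial by Claims 1 and 2. As $G$ is torsion-free, $X_1$ is therefore essentially free and ergodic.

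By the Markov property, a flip from $U$ to $U'$ multiplies the measure by the constant $\theta=\mu(U')/\mu(U)$. So by Claim 2, given $y$, the marked vertices are flipped independently, each with probability $\theta/(1+\theta)$. Thus $X$ is an independent extension of $X_1$ with positive entropy $\eta$. Lemma \ref{lem:independent} gives $X\cong X_1\times\bB(\eta)$.

It remains to check that $\mu_1$ is a Markov random field. The possible values of $y$ are the legal configurations with $U$ at every marked vertex, and this is a local condition. Let $y,y'$ be two of them that differ only on a finite set $\Lambda$. Their marked vertices agree outside $\Lambda^+=\Lambda B_{5m}$. Let $n$ and $n'$ be their numbers of marked vertices in $\Lambda^+$.

Consider the preimages of $y$ that have no flips in $\Lambda^+$. They have conditional probability $(1+\theta)^{-n}$. Replacing $y_\Lambda$ with $y'_\Lambda$ carries them bijectively onto the corresponding preimages of $y'$. This replacement scales $\mu$ by a factor that depends only on $y$ and $y'$ on $\Lambda B_1$. So, given the common restriction to $G\setminus\Lambda$, the ratio of the $\mu_1$-probabilities of $y'_\Lambda$ and $y_\Lambda$ is this factor times $(1+\theta)^{n'-n}$. The ratio depends only on coordinates within distance $10m$ of $\Lambda$, as required.
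\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:recode} we may assume that $\mu$ is a good Markov chain. If it has one state, there is nothing to prove. Otherwise $X\cong X_1\times\bB(\eta)$ as in Lemma \ref{lem:split}. By Lemma \ref{lem:recode} again, $X_1$ is conjugate to a good Markov chain, and this chain is cuttable by Theorem \ref{thm:cut}. So $X_1\times\bB(\eta)$ is Bernoulli by Theorem \ref{thm:cancel}.
\end{proof}

\end{document}
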